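\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\O{\mathcal O}\def\X{\mathcal X}\def\C{\mathcal C}\def\L{\mathcal L}
\def\F{\mathbf F}\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\m{\mathfrak m}
\def\G{\mathsf G}\def\M{\mathsf M}\def\N{\mathsf N}\def\P{\mathsf P}
\def\GL{\mathrm{GL}}\def\ur{\mathrm{ur}}\def\sm{\mathrm{sm}}
\def\rb{\bar\rho}\def\hot{\widehat\otimes}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\cInd}{c-Ind}

\title{\large\bf A $p$-adic Langlands functor on moduli stacks of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
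\begin{document}
\maketitle

\begin{abstract}
We construct a functor from smooth representations of $\GL_n(K)$ to sheaves on the stack of $G_K$-representations with a given generic residual semisimplification, compatible with $p$-adic Hodge theory and with the classical local Langlands correspondence. We need to extend the residue field, and to impose a condition on the residual constituents which holds when they have dimension at most two or are regular Fontaine--Laffaille. The resulting $p$-adic correspondence does not depend on Galois lattices, and the mod $p$ correspondence respects semisimplification.
\end{abstract}

\section{Introduction}
Fix an odd prime $p$, a finite extension $K/\Q_p$ and an integer $n\ge2$. A principal reason for putting $(\varphi,\Gamma)$-modules in families is the hope of finding a $p$-adic local Langlands correspondence for $\G:=\GL_n(K)$. The relevant stack $\X_n$ was built in \cite{EG23}, and Pham \cite{Pha23} showed that Lubin--Tate $(\varphi,\Gamma)$-modules give the same stack. Emerton, Gee and Hellmann \cite[Conj.~6.1.14]{EGH} predict a fully faithful functor from smooth representations of $\G$ to coherent complexes on $\X_n$, taking locally algebraic types to Cohen--Macaulay sheaves on potentially crystalline loci.

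For $\GL_2(\Q_p)$, with $p\ge5$ and fixed central character, such a functor is constructed in \cite{DEG}. A version over Wang-Erickson's stacks of Galois representations is constructed in \cite{JNWE}. For general $n$ and $K$ one has the patched module of \cite{CEG+}, which lives over a framed deformation ring of a single $\rb$. It carries no evident action of $\mathrm{Aut}(\rb)$, because the global representation used in patching is irreducible. So it does not give a sheaf on the stack, even formally. In particular, two representations with the same semisimplification are treated by unrelated globalizations, and the Banach space attached to a $p$-adic representation depends a priori on a lattice.

Our purpose is to pass from the framed deformation ring to the stack. Let $\O$ be the ring of integers of a large finite extension $E/\Q_p$, with residue field $\F$. Let $\rb=\rb_1\oplus\dots\oplus\rb_d$ be $n$-dimensional over $\F$, with each $\rb_i$ absolutely irreducible. Let $\X_{\rb}$ be the algebraic stack of \cite{WE18} classifying representations with residual semisimplification $\rb$. Its formal completion is a piece of $\X_n$ \cite[\S6.7]{EG23}. We call $\rb$ \emph{generic} if, for some ordering and all $i<j$, the constituents $\rb_i,\rb_j$ differ in dimension or in determinant, and $\rb_i\not\cong\rb_j(1)$. We also ask that each $\rb_i$ be \emph{good}, a weak smoothness condition on one of its deformation rings (Definition~\ref{good}).

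\begin{thm}[Theorem~\ref{main}]\label{intro1}
Assume that $\rb$ is generic with good constituents. There are an algebraically closed field $k\supseteq\F$ and an $\O$-linear functor
\[
\cInd_{\GL_n(\O_K)}^{\G}\sigma\longmapsto M(\sigma)
\]
from compact inductions of finite length smooth $\O[\GL_n(\O_K)]$-modules to coherent sheaves on the base change $\X_{\rb,k}$, which is exact in $\sigma$. For every lattice $\sigma^\circ$ in a potentially crystalline type of regular weight:
\begin{itemize}
\item[\emph{(1)}] $M(\sigma^\circ)$ is zero or maximal Cohen--Macaulay on the corresponding potentially crystalline locus;
\item[\emph{(2)}] $M(\sigma^\circ)[1/p]$ is locally free of rank at most one there, and of rank one at potentially diagonalizable points;
\item[\emph{(3)}] the Hecke algebra of the type acts through the classical local Langlands correspondence.
\end{itemize}
\end{thm}

Here $\mathrm{Aut}(\rb)$ is a torus $T$, and the problem is to make a patched module $T$-equivariant. An irreducible global $\bar r$ has only scalar automorphisms, but it may satisfy $\bar r\otimes\eta\cong\bar r$. If $\eta$ is trivial at $p$, then twisting automorphic forms by $\eta$ commutes with the $p$-adic group, while on local deformations it acts by an automorphism of $\bar r|_{G_K}$. We realize any given element of $T$ of suitable large prime order $m$ in this way, by tensoring a globalization with an $m$-dimensional Heisenberg representation. This multiplies the rank by $m$, and we return to $\GL_n(K)$ by taking ordinary parts. Finally we let $m\to\infty$ in an ultraproduct. The symmetries of finite order then become one symmetry generating a Zariski dense subgroup of $T$.

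The next result shows that the hypothesis on the constituents is often automatic.

\begin{prop}[Proposition~\ref{examples}]
Absolutely irreducible representations of dimension at most $2$ are good. If $K/\Q_p$ is unramified, so are those with a crystalline lift of regular weights in $[0,p-2]$.
\end{prop}

Thus Theorem~\ref{intro1} applies, for every $K$, to all generic sums of characters and to all generic reducible $\rb$ of dimension $3$. For unramified $K$ it applies to all generic regular Fontaine--Laffaille $\rb$. Taking fibers gives the following.

\begin{cor}[Corollary~\ref{points}]
To representations $\rb'$ and $\rho$ over $\overline\F_p$ and $\overline\Q_p$ with residual semisimplification $\rb$ one can attach an admissible smooth $\pi(\rb')\neq0$ and an admissible unitary Banach representation $\Pi(\rho)$, so that:
\begin{itemize}
\item[\emph{(1)}] $\pi(\rb')$ has a finite filtration whose associated graded embeds in $\pi(\rb)$;
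\item[\emph{(2)}] $\Pi(\rho)$ depends only on $\rho$, and each lattice in $\rho$, with reduction $\rb'$ say, gives a lattice in $\Pi(\rho)$ whose reduction embeds in $\pi(\rb')$.
\end{itemize}
\end{cor}

Property (1) is in line with the predictions of \cite{BP12,BHH+}. We fall short of the conjecture of \cite{EGH} in several ways. The semisimplification $\rb$ does not vary, the field $k$ is large, and the functor depends on choices. We prove neither full faithfulness nor that $\Pi(\rho)\ne0$ for every $\rho$.

The patching follows \cite{CEG+}, in the form given in \cite{Sch18}. Tensoring with an induced character goes back to Harris \cite{Har09}. Twisting acts on patched rings in \cite{KW09}, and self-twists give gradings on deformation rings in \cite{DM}. The material on ordinary parts is due to Hida and Emerton. What we add is the Heisenberg globalization and the passage from finite symmetries to a torus action.

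\section{Generalities on Langlands functors}
\subsection{Setup}
Let $\varpi$ be a uniformizer of $\O$, let $\G_0:=\GL_n(\O_K)$, and let $\G_s$ be its $s$th congruence subgroup. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\ur_a$ is the unramified character sending geometric Frobenius to $a$. We abbreviate ``potentially diagonalizable'' \cite{BLGGT} to PD. This property does not depend on a lattice.

An $l$-dimensional de Rham representation $s$ has (dominant) \emph{weight} $\lambda$ if its $\kappa$-labeled Hodge--Tate weights are the $\lambda_{\kappa,j}+l-j$. Put $|\lambda|:=\max|\lambda_{\kappa,j}|$, and let $W_\lambda$ be the algebraic representation of highest weight $\lambda$. Define $\pi_\sm(s)$ by
$\mathrm{rec}(\pi_\sm(s)\otimes|\det|^{(1-l)/2})=\mathrm{WD}(s)^{F\text{-ss}}$, and put
\[
\Pi_{\rm alg}(s):=\pi_\sm(s)\otimes W_\lambda^\vee .
\]
Its central character is $\epsilon^{l(l-1)/2}\det s$.

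A \emph{type} is a pair $\xi=(\lambda,\tau)$ with $\tau$ an inertial type. Assertions about $\xi$ are made after a finite extension of $E$, which we suppress. Let $(R,\m)$ be the universal lifting ring of $\rb$, and $R^\xi$ its reduced $\O$-flat quotient classifying potentially crystalline lifts of type $\xi$. By \cite{Kis08}, $R^\xi[1/p]$ is regular and $R^\xi$ is zero or equidimensional of dimension $1+e$, where
\[
e:=n^2+[K:\Q_p]n(n-1)/2 .
\]
By \cite[Thm.~3.7]{CEG+} there is a smooth $\G_0$-representation $\sigma(\tau)$ with the following property. If $\pi_\sm(s)$ has a Whittaker model, then it contains $\sigma(\tau)$ exactly when $s$ is potentially crystalline of inertial type $\tau$, and then only once. Put $\sigma(\xi):=\sigma(\tau)\otimes W_\lambda^\vee$. By \cite[Thm.~4.1]{CEG+} there is a homomorphism
\[
\iota_\xi:\mathrm{End}_\G(\cInd_{\G_0}^\G\sigma(\xi))\to R^\xi[1/p]
\]
interpolating the classical local Langlands correspondence.

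\begin{defn}\label{good}
An absolutely irreducible $\bar s$ is \emph{good} if there are a type $\xi$, an irreducible component $C$ of $\Spec R_{\bar s}^\xi$ containing a PD point, and a generic point of the special fiber of $C$ at which $R_{\bar s}^\xi/\varpi$ is reduced.
\end{defn}

From now on $\rb$ is generic, with its constituents ordered accordingly.

\subsection{The stack}\label{stack}
Let $T=\mathbf G_m^d$ be the group of block scalar matrices, with character group $X=\Z^d$. It acts on lifts of $\rb$ by conjugation, so each $R/\m^s$ is $X$-graded.

As $\rb$ is multiplicity free, $\X_{\rb}=[\Spec A/T]$, where $A$ is a finitely generated $X$-graded algebra over the pseudodeformation ring $A_0$; see \cite[\S\S2--3]{WE18}. The point $\rb$ is the unique maximal homogeneous ideal of $A$, and it lies in every nonempty $T$-stable closed subset. Let $\widehat A$ be the completion there. The space of framed representations is $(\GL_n\times\Spec A)/T$. Choosing a formal complement to $T$ in $\GL_n$, we get
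\begin{equation}\label{slice}
R\cong\widehat A[[u_1,\dots,u_{n^2-d}]],
\end{equation}
where the universal lift is conjugate to the representation over $\widehat A$, and $R\to R/(u)=\widehat A$ is $T$-equivariant. Let $[\Spec A^\xi/T]$ be the reduced $\O$-flat potentially crystalline locus of \cite{WE18}. Comparing $\overline\Q_p$-points gives $R^\xi=\widehat{A^\xi}[[u]]$.

For an algebraically closed $k\supseteq\F$, put $\O_k:=\O\otimes_{W(\F)}W(k)$, $R_k:=R\hot_\O\O_k$ and $A_k:=A\otimes_{A_0}(A_0\hot_\O\O_k)$. Then $\X_{\rb,k}:=[\Spec A_k/T]$. Completion is an exact equivalence from coherent sheaves on $\X_{\rb,k}$ to finite $\widehat A_k$-modules equipped with compatible gradings modulo the powers of the maximal ideal \cite[Thm.~1.6]{AHR}.

\subsection{Functors}
Let $\C$ be the full subcategory of smooth $\O[\G]$-modules formed by the $\cInd_{\G_0}^\G\sigma$ with $\sigma$ of finite length. By an \emph{exact functor over $R_k$} we mean an $\O$-linear functor from $\C$ to finite $R_k$-modules, written $\sigma\mapsto M(\sigma)$, which is exact in $\sigma$. For a lattice $\sigma^\circ$ we put $M(\sigma^\circ):=\varprojlim M(\sigma^\circ/\varpi^s)$. This is a finite $\O$-flat $R_k$-module with an action of $\mathrm{End}_\G(\cInd\sigma^\circ)$.

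\begin{defn}\label{arith}
We say that $M$ is \emph{arithmetic at $\xi$} if for every lattice $\sigma^\circ\subset\sigma(\xi)$:
\begin{itemize}
\item[(A1)] $M(\sigma^\circ)$ is zero or a maximal Cohen--Macaulay $R^\xi_k$-module;
\item[(A2)] $M(\sigma^\circ)[1/p]$ is locally free over $R_k^\xi[1/p]$ of rank at most one, and of rank one over each component of $\Spec R^\xi$ containing a PD point;
\item[(A3)] the Hecke algebra acts on $M(\sigma^\circ)[1/p]$ through $\iota_\xi$.
\end{itemize}
A \emph{Langlands functor} is an exact functor which is arithmetic at every $\xi$. We use the same words for functors to coherent sheaves on $\X_{\rb,k}$, with $A^\xi$ in place of $R^\xi$.
\end{defn}

For $t\in T(k)$, a \emph{$t$-symmetry} of $M$ is an $\O_k$-linear automorphism $\Phi$ of the functor $M$ which is semilinear for the action on $R_k$ of the Teichm\"uller lift $[t]$.

Fix a finite set $\Xi$ of types such that every irreducible smooth $\F[\G_0]$-module embeds in the reduction of a lattice in some $\sigma(\xi)$ with $\xi\in\Xi$. Dual Weyl modules provide such a set.

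\begin{lem}\label{depth}
If $M$ is arithmetic at all $\xi\in\Xi$, then each nonzero $M(\sigma)$ is Cohen--Macaulay of dimension $e$, with support in $\bigcup_{\xi\in\Xi}\Spec R_k^\xi/\varpi$.
\end{lem}
\begin{proof}
The claim on supports follows from exactness. Take an irreducible $\sigma$ for which the depth $\delta$ of $M(\sigma)$ is least. Then every $M(\sigma'')$ has depth at least $\delta$. An exact sequence $0\to\sigma\to\sigma^\circ/\varpi\to\sigma''\to0$ gives $\delta\ge\min(e,\delta+1)$, so $\delta\ge e$.
\end{proof}

\subsection{Limits and descent}
\begin{prop}\label{limit}
Let $M_j$, $j\ge1$, be exact functors over $R_{k_j}$, each with a $t_j$-symmetry. Assume that for each $\xi$ almost all $M_j$ are arithmetic at $\xi$. Let $k=\prod_{\mathcal U}k_j$ be a nonprincipal ultraproduct, and $t=(t_j)\in T(k)$. Then
\[
M(\sigma):=\varprojlim_s\ \prod\nolimits_{\mathcal U}M_j(\sigma)/\m^s
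\]
is a Langlands functor over $R_k$ with a $t$-symmetry.
\end{prop}
\begin{proof}
We have $\prod_{\mathcal U}R_{k_j}/\m^s=R_k/\m^s$, so $M$ is a functor to $R_k$-modules, and it inherits a $t$-symmetry. We may assume that all $M_j$ are arithmetic at $\Xi$. Choose $y_1,\dots,y_e\in\m$ such that $R^\xi/(\varpi,y)$ is Artinian for all $\xi\in\Xi$. By Lemma~\ref{depth}, $M_j(\sigma)/(y_1^s,\dots,y_e^s)$ is exact in $\sigma$. Its length is $s^e$ times the multiplicity of $M_j(\sigma)$ with respect to $y$. By (A2) this multiplicity is at most the length of $\sigma$ times the largest multiplicity of the $R^\xi/\varpi$, $\xi\in\Xi$. The bound does not depend on $j$. Hence $M(\sigma)$ is finite over $R_k$, and we may replace $\m^s$ by $(y_1^s,\dots,y_e^s)$ in its definition. It follows that $M$ is exact.

Fix $\xi$ with $R^\xi\ne0$. Choose a Noether normalization $S=\O[[z_1,\dots,z_e]]\subset R^\xi$ and an element $z\in R^\xi$ generating $R^\xi\otimes_S\mathrm{Frac}\,S$. Its characteristic polynomial $f$ is separable, with coefficients in $S$. Let $f_{\rm PD}$ be the factor of $f$ given by the components with a PD point. Condition (A1) says that $M_j(\sigma^\circ)$ is an $R^\xi_{k_j}$-module which is free over $S_{k_j}$. It implies local freeness over the regular ring $R_{k_j}^\xi[1/p]$. Condition (A2) then says that the characteristic polynomial $f_j$ of $z$ on $M_j(\sigma^\circ)$ satisfies $f_{\rm PD}\mid f_j\mid f$. Freeness of bounded rank and divisibility of monic polynomials pass to the limit. So does (A3), which is a collection of identities $p^aH=p^a\iota_\xi(H)$ with $a$ depending only on the Hecke operator $H$.
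\end{proof}

\begin{prop}\label{descent}
Suppose that a Langlands functor $M$ over $R_k$ has a $t$-symmetry $\Phi$, where $x(t)\ne1$ for all nonzero $x\in X$. Then there is a Langlands functor on $\X_{\rb,k}$.
\end{prop}
\begin{proof}
The finite length $\O_k$-module $M(\sigma)/\m^s$ is the direct sum, over $a\in k^\times$, of the submodules $M_a$ on which $\Phi-[a]$ is nilpotent. An element of $R_k/\m^s$ of degree $x$ maps $M_a$ to $M_{x(t)a}$. View $X$ as a subgroup of $k^\times$ by $x\mapsto x(t)$, and choose coset representatives. If $a=x(t)a_0$ with $a_0$ a representative, give $M_a$ degree $x$. This makes $M(\sigma)/\m^s$ a graded module, compatibly with $s$ and with all morphisms in $\C$.

By Lemma~\ref{depth} and $R^\xi=\widehat{A^\xi}[[u]]$, the sequence $u$ of \eqref{slice} is regular on each $M(\sigma)$ and $M(\sigma^\circ)$. So $\sigma\mapsto M(\sigma)/(u)$ is an exact functor to graded $\widehat A_k$-modules satisfying (A1)--(A3). By \S\ref{stack} it is the completion of a functor to coherent sheaves on $\X_{\rb,k}$. For each of (A1)--(A3), the closure of the locus where it fails is $T$-stable. By faithful flatness of completion this closure misses $\rb$, so it is empty. For (A2) we also use that every PD point has, over $\overline\Z_p$, a lattice with reduction $\rb$.
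\end{proof}

\section{Globalizations with a self-twist}\label{glob}
If $p\mid n$, we append to our list an unramified character $\rb_{d+1}$, enlarging $E$, so that the list remains generic. Let $d'\in\{d,d+1\}$ be the length of the list and $b$ its total dimension. Thus $p\nmid 2b$.

Fix a prime $m\equiv1\bmod{p-1}$ with $m>\max(b,\#\F)$, a primitive $m$th root of unity $\zeta\in\overline\F_p$, and integers $a_1,\dots,a_{d'}$. Put $N:=bm$ and
\[
\bar s_{a,i}:=\rb_i\otimes\ur_{\zeta^a}\qquad(0\le a<m,\ 1\le i\le d'),
\]
ordered lexicographically. The characters $\det\rb_i$ and $\bar\epsilon$ have order prime to $m$. So the $m$-part of the determinant shows that this longer list is again generic.

For a CM field $F$, a \emph{polarized} representation is a homomorphism $\bar r:G_{F^+}\to\mathcal G_N(\overline\F_p)$ with multiplier $\bar\epsilon^{1-N}\delta_{F/F^+}^N$, in the notation of \cite{CHT}. We also write $\bar r$ for the associated representation of $G_F$. It is \emph{PD automorphic} if it lifts to the representation of a regular algebraic conjugate self-dual cusp form which is PD at $p$.

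We use the following consequence of \cite[Prop.~A.2, Cor.~A.7]{EG14}. Let $\rb_0$ be a semisimple $b$-dimensional representation of $G_K$. Then there are a CM field $F_0$ and a PD automorphic polarized $\bar r_0$ with these properties. Each $w\mid p$ in $F_0^+$ splits as $\tilde w\tilde w^c$, with $F_{0,\tilde w}\cong K$ and $\bar r_0|_{\tilde w}\cong\rb_0$. The field cut out by $\ad\bar r_0$ does not contain $\zeta_p$. The group $\bar r_0(G_{F_0(\zeta_p)})$ is adequate and contains $\mathrm{SL}_b(\F_0)$, for a finite field $\F_0$ as large as we wish.

\begin{prop}\label{heis}
There are a CM field $F$, a polarized $\bar r$ of dimension $N$, a character $\eta:G_F\to\mu_m$ and $h\in\GL_N(\overline\F_p)$ with $h^m=1$, such that:
\begin{itemize}
\item[\emph{(1)}] $F/F^+$ is unramified at finite places, $4\mid[F^+:\Q]$, and $\bar r$ is PD automorphic and unramified outside $p$;
\item[\emph{(2)}] each $w\mid p$ splits as $\tilde w\tilde w^c$, with $F_{\tilde w}\cong K$ and $\bar r|_{\tilde w}\cong\bigoplus\bar s_{a,i}$;
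\item[\emph{(3)}] $\eta$ is unramified everywhere, trivial at the places above $p$, and $\eta^c=\eta^{-1}$;
\item[\emph{(4)}] $h\bar rh^{-1}=\bar r\otimes\eta$ as polarized representations, and at one place $v\mid p$ the matrix $h$ acts on $\bar s_{0,i}=\rb_i$ by $\zeta^{a_i}$, up to a common scalar;
\item[\emph{(5)}] $\Gamma:=\bar r(G_{F(\zeta_p)})$ is adequate, the eigenprojections of its elements with distinct eigenvalues span $M_N(\overline\F_p)$, and the field cut out by $\ad\bar r$ does not contain $\zeta_p$.
\end{itemize}
\end{prop}
In (4), $\eta$ is extended to a cocycle on $G_{F^+}$ by $\eta(gc)=\eta(g)$, for a fixed complex conjugation $c$.
\begin{proof}
Take $(F_0,\bar r_0)$ as above for $\rb_0:=\bigoplus\rb_i\otimes\ur_{\zeta^{-a_i}}$. Let $F_1$ be the field cut out by $\bar r_0$ and $\bar\epsilon$. Choose two places $u_1,u_2\nmid p$ of $F_0^+$ which split completely in $F_1$.

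By the Grunwald--Wang theorem there is a cyclic extension of $F_0^+$ of degree $m$ in which $u_1$ and the places above $p$ are inert and $u_2$ splits. It is totally real, so its compositum $F'$ with $F_0$ is CM. Let $\gamma$ generate $\mathrm{Gal}(F'/F_0)$. By the same theorem there is $\phi_0:G_{F'}\to\mu_m$ which is locally trivial above $p$ and $u_1$, unramified above $u_2$, and nontrivial at exactly one place above $u_2$. Put
\[
\phi:=\phi_0/\phi_0^c,\qquad\psi:=\phi^{(\gamma-1)^{m-2}},\qquad\eta:=\phi|_{\mathbf A_{F_0}^\times},\qquad V:=\Ind_{G_{F'}}^{G_{F_0}}\psi .
\]
Then $\psi^c=\psi^{-1}$ and $\eta^c=\eta^{-1}$. The character $\eta$ is locally trivial above $p$ and $u_1$, and nontrivial above $u_2$. In $\F_m[\gamma]$ we have $(\gamma-1)^{m-1}=\sum\gamma^j$, so $\psi^\gamma=\psi\eta|_{G_{F'}}$.

It follows that $V$ is irreducible and that its image $\mathcal V$ is a nonabelian group of order $m^3$. Its center consists of scalars, and the quotient $(\Z/m)^2$ is cut out by $F'$ and $\eta$. Frobenius elements above $u_1$ and $u_2$ generate this quotient, hence $\mathcal V$. Therefore
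\begin{equation}\label{indep}
V(G_{F_1})=\mathcal V .
\end{equation}
At each $\tilde w$ we have $V|_{\tilde w}=\bigoplus_a\ur_{\zeta^a}$. Fix $v$ and let $h_0:=V(\mathrm{Frob}_{\tilde v})$. The commutator $g\mapsto[h_0,V(g)]$ is a nontrivial character of $(\Z/m)^2$ killing $\mathrm{Frob}_{\tilde v}$. So it is a power of $\eta$, and we replace $\eta$ by this power. Put $\bar r:=\bar r_0\otimes V$ and $h:=1\otimes h_0$. The summand $\rb_i$ of $\bar r|_{\tilde v}$ involves the line $\ur_{\zeta^{a_i}}$ of $V$, on which $h_0=\zeta^{a_i}$.

Next we check automorphy. Let $r_0$ be a PD automorphic lift of $\bar r_0$. As $p-1\mid N-b$, \cite[Lem.~A.2.5]{BLGGT} gives a de Rham lift $\tilde\psi$ of $\psi$ with $\tilde\psi\tilde\psi^c=\epsilon^{b-N}$ and with Hodge--Tate weights as far apart as we like. Then $\Ind(r_0|_{G_{F'}}\otimes\tilde\psi)$ is an irreducible, regular, PD lift of $\bar r$. It is automorphic by cyclic base change and induction \cite{AC89}. In particular $\bar r$ is polarized. Now $h\bar rh^{-1}$ and $\bar r\otimes\eta$ are polarizations of the same irreducible representation, so they are conjugate by a scalar. After rescaling $h$ they are equal. Then $h^m=\pm1$, and we adjust the sign. This gives (2) and (4).

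By \eqref{indep}, $\Gamma=\Gamma_0\otimes\mathcal V$ with $\Gamma_0=\bar r_0(G_{F_0(\zeta_p)})$, and the claim on $\zeta_p$ is inherited from $\bar r_0$. Since $\Gamma_0$ is adequate and of index prime to $p$, the groups $H^1(\Gamma,\overline\F_p)$ and $H^1(\Gamma,\ad\bar r)$ vanish. Take a diagonal $g\in\mathrm{SL}_b(\F_0)$ whose entries have distinct $m$th powers. The eigenvalues of a noncentral $g'\in\mathcal V$ form a coset of $\mu_m$. So $g\otimes g'$ has distinct eigenvalues. The eigenprojections of the conjugates of $g$ span $M_b$. Those of the elements $g'$ span a space containing $\mathcal V$, hence $M_m$. As $p\nmid N$, this proves (5).

Finally, pass to a totally real solvable extension of $F_0^+$ of degree divisible by $4$ which is split at $p$, is linearly disjoint from the fields above, and kills the ramification of $F_0$, $\bar r$ and $\eta$ outside $p$ \cite[Lem.~4.1.2]{CHT}. This gives (1) and (3), and preserves the rest.
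\end{proof}

\section{Equivariant patching}
We now assume that the $\rb_i$ are good. For each $i\le d'$ we fix $\xi_i$, $C_i$ and a generic point $\mathfrak q_i$ as in Definition~\ref{good}, and we enlarge $E$ once so that the $C_i$ are geometrically irreducible.

\begin{prop}\label{finite}
Let $m\equiv1\bmod{p-1}$ be a large prime, and let $t\in T(\overline\F_p)$ satisfy $t^m=1$. For some algebraically closed $k\supseteq\overline\F_p$ there is an exact functor over $R_k$ which has a $t$-symmetry and is arithmetic at all types with $|\lambda|\le m$.
\end{prop}

The proof occupies the next three subsections. We take $m$ so large that $|\lambda|\le m$ on $\Xi$. Write $t=(\zeta^{a_i})_{i\le d}$ and apply Proposition~\ref{heis}. We replace $\O$ by a large finite unramified extension, which does not change $R_k$. We lift $\eta$ and $h$ to $\O$, keeping their orders.

\subsection{Deformation rings}\label{rings}
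At each $w\mid p$, the ordered decomposition $\bigoplus\bar s_{a,i}$ defines a flag. At $v$ we merge the first $d$ steps, so that the first graded piece is $\rb$. Let $J$ index all the other graded pieces $\bar s_j$, at all $w$. Let $b_j$ be the total dimension of the pieces preceding $\bar s_j$ in its flag. Since $h$ commutes with $\bar r|_{\tilde w}$, it is scalar on each $\bar s_{a,i}$. At each $w$ we use an $\O$-basis adapted to the decomposition in which $h$ is diagonal.

If $\bar s_j=\bar s_{a,i}$, put $\chi_j:=\epsilon^{-l_j}\ur_{[\zeta^a]}$, where $p-1\mid l_j$. Twisting by $\chi_j$ identifies $R_{\rb_i}^{\xi_i}$ with a ring $B_j:=R_{\bar s_j}^{\xi_j}$, and transports $C_i,\mathfrak q_i$ to $C_j,\mathfrak q_j$. We let the $l_j$ grow so fast along each flag that
\begin{itemize}
\item[$(*)$] all Hodge--Tate weights of each piece exceed those of the preceding piece by at least $2$, whenever the first piece at $v$ has weight $\lambda$ with $|\lambda|\le m$.
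\end{itemize}
Put $B_0:=\widehat{\bigotimes}_{j\in J}B_j$.

Let $R_w$ classify the lifts of $\bar r|_{\tilde w}$ which preserve a lift of the flag, with $j$th graded piece a point of $B_j$. Different pieces share no constituent, so the lifted flag is unique and $R_w$ is a quotient of the lifting ring. The flag is the translate of the standard one by a unique block lower unipotent matrix $g\equiv1$. We frame the graded pieces as the diagonal blocks of $g^{-1}rg$.

Let $\mathfrak n_w$ be the nilradical attached to the flag. By genericity and Tate duality, $H^2(G_K,\mathfrak n_w)=0$. So $R_w$ is a power series ring over the completed tensor product of the rings of its pieces (the first being $R$ if $w=v$). The number of variables is
\[
\dim\mathfrak n_w+\dim Z^1(G_K,\mathfrak n_w)=(2+[K:\Q_p])\dim\mathfrak n_w .
\]
Put $R_v^\xi:=R_v\otimes_RR^\xi$, and $R_w^\xi:=R_w$ for $w\ne v$. If nonzero, $R_w^\xi$ is reduced, $\O$-flat and equidimensional of dimension $1+N^2+[K:\Q_p]N(N-1)/2$. For $|\lambda|\le m$, condition $(*)$ gives $H^1=H^1_f$ for the extensions involved, so all its points are potentially crystalline. Comparing dimensions,
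\begin{equation}\label{union}
\Spec R_w^\xi\text{ is a union of components of a potentially crystalline lifting ring.}
\end{equation}

Choose a place $v_1\nmid p$ of $F^+$, split in $F$, with norm $\not\equiv1\bmod p$ and with scalar $\bar r(\mathrm{Frob}_{\tilde v_1})$. Then $\eta$ is trivial at $v_1$. All lifts at $v_1$ are unramified, and the lifting ring $R_{v_1}$ is a power series ring in $N^2$ variables. Put $\Sigma:=\{w\mid p\}\cup\{v_1\}$ and $R^{\rm loc}:=\widehat{\bigotimes}_{w\in\Sigma}R_w$.

A \emph{Taylor--Wiles set} of level $l$ is a finite set $Q$ of places outside $\Sigma$, split in $F$ and of norm $\equiv1\bmod p^l$, at which $\bar r(\mathrm{Frob})$ has distinct eigenvalues. It comes with an ordering $\alpha$ of these eigenvalues. Let $R_Q$ classify polarized deformations which are unramified outside $\Sigma\cup Q$ and give points of the $R_w$. Let $R_Q^\square$ be the version with framings $\beta_w$, $w\in\Sigma$.

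There is an integer $q_0$ such that for every $l$ there is a set $Q_l$ of level $l$ and size $q_0$ for which $R_{Q_l}^\square$ is topologically generated over $R^{\rm loc}$ by
\begin{equation}\label{count}
Nq_0-[F^+:\Q]N(N-1)/2
\end{equation}
elements. This is the argument of \cite[Prop.~4.4]{Tho12} and \cite[\S7]{Tho17}. By Proposition~\ref{heis}(5), the dual Selmer group can be killed using only places with distinct Frobenius eigenvalues. As we impose no condition at $Q$, each such place contributes $h^1-h^0=N$.

The rule $(r,(\beta_w))\mapsto(hrh^{-1}\otimes\eta^{-1},(h\beta_wh^{-1}))$ defines automorphisms $\theta$ of $R_Q$ and $R_Q^\square$ with $\theta^m=1$. Since $\eta$ is trivial at $\Sigma$, the automorphism $\theta$ conjugates each local lift by $h$. Hence it acts \emph{trivially on $B_0$ and through $[t]$ on $R$}.

\subsection{Automorphic forms}
Let $\mathbf U/F^+$ be the definite unitary group of rank $N$ which splits over $F$ and is quasi-split at all finite places. Let $Q$ be a Taylor--Wiles set. For $q\in Q$, let $\Delta_q$ be the maximal $p$-quotient of the Iwahori subgroup, and $\mathrm{Iw}_1(q)$ the kernel. Put $\Delta_Q:=\prod\Delta_q$. Consider the locally constant functions
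\[
\mathbf U(F^+)\backslash\mathbf U(\mathbf A_{F^+}^\infty)\to E/\O
\]
which are invariant under hyperspecial subgroups outside $\Sigma\cup Q$ and under the $\mathrm{Iw}_1(q)$, and which transform under the pro-$v_1$ Iwahori subgroup by a generic character of the unipotent group over the residue field. Let $\Pi_Q$ be the localization of this space at $\bar r$ and at the eigenvalues of the $U_q$-operators given by $\alpha$.

This is an admissible representation of $\widetilde\G:=\prod_{w\mid p}\GL_N(K)$. The level at $v_1$ makes all arithmetic stabilizers prime to $p$. So $\Pi_Q$ is injective as a smooth representation of $\Delta_Q\times\prod\GL_N(\O_K)$ over $\O$.

By base change \cite{Lab11}, each automorphic representation $\pi$ which contributes has multiplicity one and is determined by its Galois representation $r_\pi$. At split places $\pi$ has a Whittaker model, and local-global compatibility holds, including at $p$ \cite{Car14}. The component $\pi_{v_1}$ is an irreducible unramified principal series, so it contains the generic character once.

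\begin{lem}\label{twist}
We have $\Pi_Q^{\Delta_Q}\cong\Pi_\emptyset$. Moreover $\Pi_Q$ has a $\widetilde\G$-equivariant automorphism which takes forms with Galois representation $r$ to forms with Galois representation $r\otimes\eta$.
\end{lem}
\begin{proof}
We may argue with $\O$-valued forms of finite level, one $q\in Q$ at a time. Write $q$ also for the norm. The restriction $r_\pi|_{\tilde q}$ is a sum of tame characters $\gamma_i$ with distinct reductions. So $\pi_q$ is an irreducible principal series, and $\pi_q^{\mathrm{Iw}_1(q)}$ is a sum of $N!$ lines, cut out by the integral idempotents $e_\alpha$ attached to the orderings. Put $x_{ij}:=(\gamma_i/\gamma_j)(\mathrm{Frob})$, so that $x_{ij}\not\equiv1$.

Iwahori invariants occur only if $\pi_q$ is unramified. On a spherical vector, $e_\alpha$ followed by the trace is multiplication by $\prod_{i<j}(q-x_{ij}^{\pm1})/(1-x_{ij}^{\pm1})$, the sign depending on conventions. This is a unit, as $q\equiv1$. Thus $e_\alpha$ is a split injection between lattices of equal rank, which gives the first claim.

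Let $s=(i,i+1)$, with Hecke operator $T_s$, and put $x=x_{i,i+1}$. On the $\alpha$-line, $e_\alpha T_se_{s\alpha}T_s$ is multiplication by
\[
\frac{(q-x)(q-x^{-1})}{(1-x)(1-x^{-1})}
\]
if $\gamma_i/\gamma_{i+1}$ is unramified, and by $q$ otherwise. Both are units. So $e_{s\alpha}T_s$ is an isomorphism from the $\alpha$-part to the $s\alpha$-part, commuting with everything away from $q$.

The restriction of $\eta^{(m+1)/2}$ to the norm one ideles has base change $\eta$. Compose it with the determinant of $\mathbf U$. Multiplication by the resulting character preserves the level, commutes with $\widetilde\G$, and twists Galois representations by $\eta$. As $\bar r\otimes\eta\cong\bar r$, it maps $\Pi_Q$ to the space defined by another ordering. We return to $\alpha$ by the isomorphisms just constructed.
\end{proof}

Let $\P\subset\widetilde\G$ be the upper triangular parabolic subgroup of the shape of our flags, with Levi factor $\M=\G\times\M'$. Let $\Pi_Q^{\rm ord}$ be the direct summand of Emerton's $\Ord_\P\Pi_Q$ on which, for each $j\in J$, the center of the $j$th block acts residually by
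$\bar\epsilon^{n_j(n_j-1)/2}\det(\bar s_j\otimes\bar\epsilon^{b_j})$, where $n_j=\dim\bar s_j$. Let $\sigma'$ be a lattice in $\bigotimes_{j\in J}\sigma(\xi_j\otimes\epsilon^{b_j})$, stable under the standard maximal compact subgroup $\M_0'$. Taking Pontryagin duals, define
\[
H_Q(\sigma):=\Hom_{\G_0\times\M'_0}(\sigma\otimes\sigma',\Pi_Q^{\rm ord})^\vee .
\]
By Frobenius reciprocity this is a functor on $\C$. By Lemma~\ref{control}(1) it is exact in $\sigma$, and it takes lattices to finite free $\O[\Delta_Q]$-modules. For a point $r$ of $R_Q$, let $\rho_r$ be the first graded piece at $v$.

\begin{lem}\label{classical}
Let $\sigma^\circ$ be a lattice in $\sigma_\sm\otimes W_\lambda^\vee$, with $\sigma_\sm$ smooth and $|\lambda|\le m$. There is a Hecke equivariant isomorphism
\[
\Hom_\O(H_Q(\sigma^\circ),\overline\Q_p)\cong\bigoplus_r\Hom_{\G_0}(\sigma_\sm,\pi_\sm(\rho_r)),
\]
where $r$ runs over the automorphic points of $R_Q$ with $\rho_r$ of weight $\lambda$. Each $\pi_\sm(\rho_r)$ has a Whittaker model.
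\end{lem}
\begin{proof}
Apply Lemmas~\ref{control}(2) and~\ref{jacquet}, using $(*)$. The $\pi$ which occur are those for which each $r_\pi|_{\tilde w}$ has a flag whose pieces $s_j$, $j\in J$, are potentially crystalline of type $\xi_j$, with determinant lifting $\det\bar s_j$. Each such $\pi$ contributes the stated summand, as all the other multiplicity spaces are lines.

It remains to see that $s_j$ lifts $\bar s_j$. We use induction on $n_j$, the case $n_j=1$ being clear. Let $n_j>1$. If $w\neq v$, all constituents of $\bar r|_{\tilde w}$ of smaller dimension are used up by smaller pieces, so the reduction of $s_j$ is irreducible. If $w=v$, then $\det\bar s_j$ has nontrivial $m$-part, so the reduction of $s_j$ has a constituent $\bar s_{a,i}$ with $a\ne0$. Those of smaller dimension are used up, so it is again irreducible. By genericity it is $\bar s_j$. As $\bar r|_{\tilde w}$ is multiplicity free, the flag lifts the standard one.
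\end{proof}

Apply this to $\sigma^\circ=\O[\G_0/\G_s]$. The unramified Hecke algebra of $H_Q(\sigma^\circ)$ is reduced and $\O$-flat, and is therefore a quotient of $R_Q$. Every $\sigma$ of finite length is a quotient of a sum of such lattices, so $R_Q$ acts on the functor $H_Q$. As usual $\Delta_Q$ acts through $R_Q$, by the characters $\gamma_i$. The automorphism of Lemma~\ref{twist}, or its inverse, is $\theta$-semilinear on $H_Q$. It extends to a $\theta$-semilinear automorphism $\Phi$ of the functor
\[
H_Q^\square:=H_Q\otimes_{R_Q}R_Q^\square .
\]
If $\sigma^\circ\subset\sigma(\xi)$ with $|\lambda|\le m$, Lemma~\ref{classical} also shows that $R$ acts on $H_Q^\square(\sigma^\circ)$ through $R^\xi$, and that (A3) holds for this module.

\subsection{Patching and specialization}
Patch over the sets $Q_l$ with an ultrafilter, as in \cite[\S9]{Sch18}:
\[
R_\infty:=\varprojlim_s\prod\nolimits_{\mathcal U}R^\square_{Q_l}/\m_{Q_l}^s,\qquad
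H_\infty(\sigma):=\varprojlim_s\prod\nolimits_{\mathcal U}H^\square_{Q_l}(\sigma)/\m_{Q_l}^s ,
\]
where $\m_{Q_l}$ is the maximal ideal of $R^\square_{Q_l}$. Both $\theta$ and $\Phi$ pass to the limit. The groups $\Delta_{Q_l}$ and the framings give a map $S_\infty\to R_\infty$ from a power series ring over $\O$ in $Nq_0+N^2\#\Sigma$ variables, with augmentation ideal $\mathfrak a$. We do not need $\theta$ to preserve $S_\infty$. The functor $H_\infty$ is exact. It takes lattices to finite free $S_\infty$-modules, and $\F[\G_0]$-modules to finite free $S_\infty/\varpi$-modules. Moreover $H_\infty/\mathfrak a=H_\emptyset$.

By \eqref{count}, $R_\infty$ is a quotient of $R\hot B$, where $B:=B_0[[x_1,\dots,x_g]]$ and
\[
\dim R^\xi\hot B=\dim S_\infty\qquad\text{whenever }R^\xi\ne0 .
\]
Since $\theta^m=1$ and $p\nmid m$, we may choose the images of the $x_i$ to be eigenvectors of $\theta$.

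\begin{lem}\label{rank}
Let $\sigma^\circ\subset\sigma(\xi)$ with $|\lambda|\le m$. Then $H_\infty(\sigma^\circ)$ is zero or maximal Cohen--Macaulay over $R^\xi\hot B$. After inverting $p$ it is locally free of rank at most one. If a component $C$ of $\Spec R^\xi$ has a PD point, the rank is one on the component lying over $C$ and all the $C_j$.
\end{lem}
\begin{proof}
The first claim follows from freeness over $S_\infty$ and the equality of dimensions. It implies local freeness, as $(R^\xi\hot B)[1/p]$ is regular. Each component of the support is finite and surjective over $\Spec S_\infty$, so it has a point above $\mathfrak a$. The fiber there is a Hecke eigenspace in $H_\emptyset(\sigma^\circ)[1/p]$, which is a line by Lemma~\ref{classical}.

For the last claim we may assume $C$ geometrically irreducible. There is then a unique component over $C$ and the $C_j$ \cite[Lem.~3.3]{BLGHT}. Choose PD points on $C$ and on the $C_j$. Their direct sums are regular PD lifts $r_w$ of the $\bar r|_{\tilde w}$. We use \cite[Thm.~4.4.1]{BLGGT} in the form \cite[Thm.~A.4.1]{BLGG}. Since $\bar r$ is PD automorphic, $\Gamma$ is adequate and $\zeta_p\notin F$, it provides an automorphic lift $r$, unramified outside $p$, such that $r|_{\tilde w}$ and $r_w$ lie on the same component of a potentially crystalline lifting ring for all $w\mid p$. These components are disjoint in characteristic $0$. So by \eqref{union}, $r$ is a point of $R_\emptyset$ whose graded pieces lie on $C$ and the $C_j$. By Lemma~\ref{classical} it is in the support of $H_\emptyset(\sigma^\circ)$.
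\end{proof}

\begin{proof}[Proof of Proposition~\ref{finite}]
It remains to remove $B$ without losing exactness. For $\sigma$ of finite length, $H_\infty(\sigma)$ is zero or Cohen--Macaulay of dimension $\dim S_\infty-1$. It is supported on the union of the $\Spec(R^\xi\hot B)/\varpi$, $\xi\in\Xi$. So $x_1,\dots,x_g$ is part of a system of parameters, hence a regular sequence. Thus $H_\infty/(x)$ is exact, and Lemma~\ref{rank} holds for it with $B_0$ in place of $B$.

Let $\mathfrak q\subset B_0$ be a minimal prime of $\widehat\bigotimes_j B_j/\mathfrak q_j$. This last ring is reduced because $\F$ is perfect, and it agrees with $B_0/\varpi$ after localizing at $\mathfrak q$, by goodness. So $B_{0,\mathfrak q}$ is a discrete valuation ring with uniformizer $\varpi$, lying over all the $C_j$. Let $k$ be an algebraic closure of its residue field. By formal smoothness there is a local $\O$-algebra map $B_{0,\mathfrak q}\to\O_k$. The induced map $R\hot B_0\to R_k$ is flat, by the local criterion applied to the powers of $\m$. Put
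\[
M(\sigma):=\bigl(H_\infty(\sigma)/(x)\bigr)\otimes_{R\hot B_0}R_k .
\]
This is an exact functor. A system of parameters of $R^\xi$ is regular on $H_\infty(\sigma^\circ)/(x)$, hence on $M(\sigma^\circ)$, which gives (A1). Condition (A2) follows from Lemma~\ref{rank} by pullback, and (A3) is inherited from the $H^\square_{Q_l}$. Finally $\theta$ preserves $(x)$, fixes $B_0$, and acts on $R$ through $[t]$. So $\Phi$ induces a $t$-symmetry of $M$.
\end{proof}

\subsection{Passage to the stack}
\begin{thm}\label{main}
If $\rb$ is generic with good constituents, then there is a Langlands functor on $\X_{\rb,k}$ for some algebraically closed field $k$.
\end{thm}
\begin{proof}
For each large prime $m\equiv1\bmod{p-1}$, put $a:=\lfloor m^{1/(d+1)}\rfloor$ and $t_m:=(\zeta^a,\zeta^{a^2},\dots,\zeta^{a^d})$. For fixed nonzero $x\in\Z^d$ and large $m$ we have $0<|\sum x_ia^i|<m$, so $x(t_m)\ne1$. Apply Proposition~\ref{finite} to each $t_m$, and then Proposition~\ref{limit}. We obtain a Langlands functor over $R_k$ with a $t$-symmetry, where $x(t)\ne1$ for all $x\neq0$. Now apply Proposition~\ref{descent}.
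\end{proof}

\section{Examples and the correspondence on points}
\begin{prop}\label{examples}
An absolutely irreducible $\bar s$ is good if $\dim\bar s\le2$, or if $K/\Q_p$ is unramified and $\bar s$ has a crystalline lift with regular weights in $[0,p-2]$.
\end{prop}
\begin{proof}
Crystalline lifting rings of characters are formally smooth. In the Fontaine--Laffaille case the ring is formally smooth \cite[\S2.4.1]{CHT} and its points are PD \cite[Lem.~1.4.3]{BLGGT}. If $\dim\bar s=2$, then $\bar s$ has a tamely potentially Barsotti--Tate lift \cite[App.~A]{CEGSb}. Such lifts are PD \cite[Lem.~4.4.1]{GK14}, and their lifting ring has generically reduced special fiber \cite[Thm.~4.6]{CEGSa}.
\end{proof}

Let $M$ be as in Theorem~\ref{main}, viewed as a functor to graded $A_k$-modules. Put $\sigma_s:=(\O/\varpi^s)[\G_0/\G_s]$. The group $\G$ acts by right translation on the pro-object $(\cInd\sigma_s)_s$, and hence on
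\[
\L:=\bigoplus_{x\in X}\varprojlim_sM(\sigma_s)_x .
\]
This is a quasi-coherent sheaf on $\X_{\rb,k}$, the analogue of the kernel $L_\infty$ of \cite{EGH}. Inverse limits of pseudocompact modules are exact, so $M$ extends degreewise to an exact functor on finite $\O[[\G_0]]$-modules. Thus $\L$ is flat over $\O[[\G_0]]$ and $\L\otimes_{\O[[\G_0]]}\sigma=M(\sigma)$. As $\G_1$ is pro-$p$, Nakayama's lemma shows that $\L$ is generated over $A_k\otimes_{A_{k,0}}A_{k,0}[[\G_0]]$ by finitely many homogeneous elements.

Let $\Lambda$ be $k$ or a discrete valuation ring finite over $\O_k$. For a $\Lambda$-point $y$ of $\X_{\rb,k}$ given by a continuous representation, $y^*\L$ is finite over $\Lambda[[\G_0]]$. If $y=\rb'$, let $\pi(\rb')$ be its continuous $k$-dual. If $y$ is a lattice in $\rho$, put $\Pi(\rho):=\Hom^{\rm cts}_\Lambda(y^*\L,\Lambda)[1/p]$. Both are admissible representations of $\G$.

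\begin{cor}\label{points}
Let $\rb'$ and $\rho$ be representations over $\overline\F_p$ and $\overline\Q_p$ with residual semisimplification $\rb$.
\begin{itemize}
\item[\emph{(1)}] $\pi(\rb')$ is nonzero, and has a finite filtration whose associated graded embeds in $\pi(\rb)$.
\item[\emph{(2)}] $\Pi(\rho)$ does not depend on the lattice. A lattice with reduction $\rb'$ gives an invariant unit ball whose reduction embeds in $\pi(\rb')$.
\item[\emph{(3)}] If $\rho$ is PD and regular, and $\pi_\sm(\rho)$ has a Whittaker model, then $\Pi_{\rm alg}(\rho)$ embeds in $\Pi(\rho)$.
\end{itemize}
\end{cor}
\begin{proof}
(1) By \cite[Thm.~6.4.4]{EG23}, $\rb'$ has a regular PD crystalline lift. By (A2) it lies in the support of some $M(\sigma^\circ)$, so $\pi(\rb')\ne0$. A Jordan--H\"older filtration of $\rb'$ gives a map $[\Spec k[z]/\mathbf G_m]\to\X_{\rb,k}$ sending $1$ to $\rb'$ and $0$ to $\rb$. The pullback of $\L$ is a finitely generated graded $k[[\G_0]][z]$-module $\bigoplus_iL_i$. Its fiber at $0$ is $\bigoplus L_i/zL_{i-1}$. Its fiber at $1$ has a finite filtration by the images of the $L_i$, whose graded pieces are quotients of the $L_i/zL_{i-1}$. Now dualize.

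(2) The module $y^*\L[1/p]$ is the fiber of $\L$ at the point $\rho$ of the stack. The reduction of $\Hom^{\rm cts}_\Lambda(y^*\L,\Lambda)$ embeds in $\Hom^{\rm cts}_\Lambda(y^*\L,k)=\pi(\rb')$.

(3) Let $\xi$ be the type of $\rho$. By (A2) and (A3), $\Hom_{\G_0}(\sigma(\xi),\Pi(\rho))$ is a line with the Hecke eigenvalues of $\rho$. The corresponding quotient of $\cInd\sigma(\xi)$ is the irreducible representation $\Pi_{\rm alg}(\rho)$, by \cite[\S3]{CEG+}.
\end{proof}

\appendix
\section{Ordinary parts}
We record the facts used in Lemma~\ref{classical}; compare \cite[\S3.3]{Eme10} and \cite[\S4]{BD20}. Let $\widetilde\G$ be a product of copies of $\GL_N(K)$, and $\P=\M\N$ a standard parabolic subgroup with modulus character $\delta_\P$. Subscripts denote congruence subgroups, and $I_c:=\overline\N_c\M_c\N_0$.

\begin{lem}\label{control}
Let $\Delta$ be a finite group, and $\Pi$ an admissible smooth representation of $\Delta\times\widetilde\G$ on a torsion $\O$-module, injective over $\Delta\times\widetilde\G_0$. Let $\widehat\Pi$ be its rational Tate module.
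\begin{itemize}
\item[\emph{(1)}] $\Ord_\P\Pi$ is admissible, and injective over $\Delta\times\M_0$.
\item[\emph{(2)}] Let $\widetilde W$ be an irreducible algebraic representation, $W:=\widetilde W^\N$, and $\tilde\pi\otimes\widetilde W$ the space of locally $\widetilde W$-algebraic vectors in $\widehat\Pi$. Then the locally $W$-algebraic vectors of $\Ord_\P\widehat\Pi$ form the summand of $\tilde\pi_\N\otimes\delta_\P^{-1}\otimes W$ on which the center of $\M$ has unit eigenvalues.
\end{itemize}
\end{lem}
\begin{proof}
Let $z$ be central in $\M$ and strictly contract $\N$. Its Hecke operator $U$ enlarges the subgroup of $\overline\N$ fixing a vector. So $(\Ord_\P\Pi)^{\M_c}$ is the $U$-ordinary summand of $\Pi^{I_c}$. The latter is cofinitely generated and injective over $\O[\Delta\times\M_0/\M_c]$. This gives (1).

For (2), let $\chi$ be the central character of $W$. Take a $\widetilde\G_0$-stable lattice $\widetilde W^\circ$ which is the sum of its weight spaces, and let $W^\circ:=W\cap\widetilde W^\circ$. The operator $\chi(z)z^{-1}$ preserves $\widetilde W^\circ$, is the identity on $W^\circ$, and is topologically nilpotent on the quotient. Hence the surjection
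\[
\Hom_{\N_0}(\widetilde W^\circ,\Pi)\to\Hom(W^\circ,\Pi^{\N_0})
\]
is an isomorphism on the ordinary parts for the normalized operator $U$. Take $\M_c$-invariants. As in (1), the left side becomes the ordinary part of $\Hom_{I_c}(\widetilde W^\circ,\Pi)$, whose rational Tate module is the ordinary part of $\tilde\pi^{I_c}$. By Casselman's canonical lifting, the summand of $\tilde\pi^{I_c}$ where $U$ is invertible is $(\tilde\pi_\N\otimes\delta_\P^{-1})^{\M_c}$.
\end{proof}

\begin{lem}\label{jacquet}
Let $r$ be a regular $N$-dimensional de Rham representation of $G_K$, and write $\Pi_{\rm alg}(r)=\tilde\pi\otimes\widetilde W$. Divide its weights, in increasing order, into blocks of the sizes given by $\P$. Assume that consecutive blocks are at distance at least $2$, and let $b_j$ be the number of weights before block $j$. Then the summand in Lemma~\ref{control}(2) is nonzero if and only if $r$ has an increasing filtration whose $j$th graded piece $s_j$ has the $j$th block of weights. In that case it is $\bigotimes_j\Pi_{\rm alg}(s_j\otimes\epsilon^{b_j})$. If $\tilde\pi$ has a Whittaker model, so do the $\pi_\sm(s_j)$.
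\end{lem}
\begin{proof}
A constituent of $\tilde\pi_\N$ gives a decomposition $\mathrm{WD}(r)^{\rm ss}=\bigoplus D_j$. It has unit central eigenvalues after our twist exactly when the Newton number of each $D_j$ equals the Hodge number of block $j$. A filtration as in the statement also gives a decomposition with this property.

Suppose that such a decomposition exists. The Newton polygon lies above the Hodge polygon. So $D_1\oplus\dots\oplus D_j$ consists of the smallest slopes, and the polygons meet at each break. Hence the slopes of different $D_j$ differ by at least $2$. Monodromy shifts slopes by $1$, so the decomposition is unique and is one of $(\varphi,N)$-modules with descent data. Its partial sums are weakly admissible with the smallest weights, and they give the filtration.

The segments of different $D_j$ are unlinked. So $\tilde\pi$ is the normalized induction of the representations $\tau_j$ with $\mathrm{rec}(\tau_j\otimes|\det|^{(1-N)/2})=\mathrm{WD}(s_j)^{F\text{-ss}}$. This gives the claim on Whittaker models. By the geometric lemma our summand is $\bigotimes\tau_j\otimes\delta_\P^{-1/2}\otimes W$. On a block of size $n_j$ we have $\delta_\P^{-1/2}=|\det|^{b_j+(n_j-N)/2}$, so the smooth part is $\pi_\sm(s_j\otimes\epsilon^{b_j})$. The $j$th factor of $W$ is the algebraic part of $\Pi_{\rm alg}(s_j\otimes\epsilon^{b_j})$.
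\end{proof}

\end{document}
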